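\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lindisc}{\operatorname{lindisc}}
\newcommand{\ang}{\operatorname{ang}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hardness and Approximation of Linear Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-4em}

\begin{abstract}
We study the approximability of linear discrepancy: Given a matrix $A\in\R^{m\times n}$, estimate the maximum over $w\in[0,1]^n$ of the rounding error $\min_{x\in\{0,1\}^n}\|A(w-x)\|_\infty$.

Unlike hereditary discrepancy, which has polylogarithmic approximations \cite{NTZ13,MNT20}, linear discrepancy turns out to be NP-hard to approximate within $n^{1-\varepsilon}$, already for two rows. We also give an $O(n^2\log n)$-approximation, whose ratio drops to $O(n\log n)$ for two rows. So the best possible ratio is polynomial in $n$. Work of Li and Nikolov \cite{LN20} and Manurangsi \cite{Man21} had left it open between $9/8$ and $2^{O(n)}$. The hardness proof iterates a subset-sum reduction from three-dimensional matching, using widely separated scales as in Bansal and Xu \cite{BX26}.
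\end{abstract}

\section{Introduction}

In a rounding problem, we have a matrix $A\in\R^{m\times n}$ and a fractional vector $w\in[0,1]^n$, and we look for a binary vector $x$ with $Ax$ close to $Aw$. The error that can be guaranteed for all $w$ is the \emph{linear discrepancy}
\[
\lindisc(A):=\max_{w\in[0,1]^n}\ \min_{x\in\{0,1\}^n}\|A(w-x)\|_\infty .
\]
It was introduced by Lov\'asz, Spencer and Vesztergombi \cite{LSV86}, and it is the main link between discrepancy theory and the rounding of linear programs, see e.g., \cite{Mat99,Rot13}.

\paragraph{Discrepancy and hereditary discrepancy.}
The approximability of two related measures is well understood. The discrepancy of $A$ is $\min_{x\in\{\pm1\}^n}\|Ax\|_\infty$. Charikar, Newman and Nikolov \cite{CNN11} showed that it is NP-hard to tell discrepancy $0$ from $\Omega(\sqrt n)$, even for set systems. The hereditary discrepancy is the largest discrepancy of a subset of the columns. Nikolov, Talwar and Zhang \cite{NTZ13} approximated it within a polylogarithmic factor, and Matou\v{s}ek, Nikolov and Talwar \cite{MNT20} obtained the factor $O(\log^{3/2}m)$. Hereditary discrepancy bounds linear discrepancy from above \cite{LSV86}, but the bound can be very weak. For the single row $(1,2,4,\ldots,2^{n-1})$, the two quantities are $2^{n-1}$ and $1/2$.

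\paragraph{Linear discrepancy.}
Li and Nikolov \cite{LN20} began the study of the complexity of $\lindisc(A)$. They proved that computing it is NP-hard. They gave exact polynomial time algorithms for one row, and for a constant number of rows with entries of bounded magnitude. For general matrices they gave a $2^{O(n)}$-approximation. Manurangsi \cite{Man21} then showed that a $(9/8-\varepsilon)$-approximation is $\Pi_2$-hard. As far as we know, these remain the best bounds.

This leaves the basic questions open. Can linear discrepancy be approximated within a constant or polylogarithmic factor? Can it be approximated within any polynomial factor? Is it tractable for a fixed number of rows?

\subsection{Our results}
We answer all three questions. The first and the third have a negative answer.

\begin{theorem}\label{thm:hard}
For every fixed $\varepsilon\in(0,1)$, given a nonnegative integer matrix $A$ with two rows and $n$ columns, it is NP-hard to distinguish $\lindisc(A)\le 6$ from $\lindisc(A)>6n^{1-\varepsilon}$.
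\end{theorem}

The second has a positive answer.

\begin{theorem}\label{thm:alg}
There is a deterministic polynomial time algorithm that, given a rational $m\times n$ matrix $A$, computes a number $\tau(A)$ with
\[
\lindisc(A)\le\tau(A)\le O(n^2\log n)\cdot\lindisc(A).
\]
If $m=2$, then $\tau(A)\le O(n\log n)\cdot\lindisc(A)$.
\end{theorem}

So, assuming $\mathsf P\ne\mathsf{NP}$, the optimal exponent of $n$ is exactly $1$ for two rows. For general matrices it lies between $1$ and $2$, and we do not determine it. The entries in Theorem~\ref{thm:hard} have polynomially many bits. For two rows, large entries are unavoidable by \cite{LN20}.

The proof of Theorem~\ref{thm:hard} uses scale separation, as in the work of Bansal and Xu \cite{BX26} on A/E-design. They place vectors at widely separated scales so that the expansion of one special target is forced, apart from a choice of triples in an instance of three-dimensional matching (3-DM). What remains of the target is a large multiple of the residual of that choice, and a nonzero residual is very costly to absorb. Our subset-sum gadget has a similar effect, with place values instead of coordinates.

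Two new difficulties arise. In the YES case we must round every $w$, and not just one target. Also, Theorem~\ref{thm:alg} shows that large scales alone cannot make the cost of a residual arbitrarily large. We therefore chain many copies of the gadget, so that a nonzero residual in one copy produces a special target for the next.

The algorithm extends the one-row algorithm of \cite{LN20}, which compares each entry with the sum of the smaller ones. Its analysis uses the plank theorem of Ball \cite{Ball91}.

\section{Preliminaries}
We write $a_1,\ldots,a_n$ for the columns of $A$, and $\|\cdot\|$ for the $\ell_\infty$ norm.

\paragraph{Geometric Interpretation.}
The points $Aw$ with $w\in[0,1]^n$ form a zonotope, and the points $Ax$ with $x\in\{0,1\}^n$ are the subset sums of the columns. Thus $\lindisc(A)$ is the largest distance from a point of the zonotope to a subset sum.

Two consequences will be useful. First, negating a column $a_i$ translates both sets by $-a_i$, and amounts to replacing $w_i$ by $1-w_i$. So it does not change $\lindisc(A)$. Second, every point of the zonotope equals $Aw$ for some $w$ with at most $m$ fractional coordinates, as we can take a vertex of its preimage in $[0,1]^n$.

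\paragraph{The Plank Theorem.}
We need the following case of Ball's theorem, applied to the space $\ell_1^m$.

\begin{theorem}[\cite{Ball91}]\label{thm:plank}
For any $v_1,\ldots,v_n\in\R^m$, there is a $u\in\R^m$ with $\|u\|_1\le1$ and $|\ip{u}{v_i}|\ge\|v_i\|/n$ for all $i$.
\end{theorem}

\paragraph{3-dimensional Matching (3-DM).}
An instance $\mathcal I$ consists of $r\ge1$ triples on $3q$ elements, described by an incidence matrix $B\in\{0,1\}^{3q\times r}$. A perfect matching is a vector $\xi\in\{0,1\}^r$ with $B\xi=\one$. Deciding whether one exists is NP-complete \cite{Karp72}.

As in Karp's reduction to subset sum, we read vectors as numbers in base $r+1$. Let
\[
\gamma_i:=\sum_{j=1}^{3q}B_{ji}(r+1)^{j-1},\qquad T:=\sum_{j=1}^{3q}(r+1)^{j-1},
\]
so that $1\le\gamma_i\le T$. The \emph{residual} of $\xi\in\{0,1\}^r$ is
\begin{equation}\label{eq:residual}
\rho(\xi):=T-\sum_{i=1}^r\gamma_i\xi_i=\sum_{j=1}^{3q}\bigl(1-(B\xi)_j\bigr)(r+1)^{j-1}.
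\end{equation}
It is an integer, and it is at most $T$. Each $(B\xi)_j$ is a digit in $\{0,\ldots,r\}$, so $\rho(\xi)=0$ iff $\xi$ is a perfect matching.

\section{The Reduction and Hardness}

From an instance $\mathcal I$ and an integer $K\ge1$, we build a matrix $A$ with two rows such that:

\quad (i) Completeness: If $\mathcal I$ has a perfect matching, then $\lindisc(A)\le6$.

\quad (ii) Soundness: Otherwise, $\lindisc(A)\ge K$.

The number of columns will be at most $K$ times a polynomial in the size of $\mathcal I$.

The first row of $A$ holds a positive integer \emph{weight} for each column. The second row is $1$ on certain \emph{marked} columns and $0$ elsewhere. The columns come in levels $0,1,\ldots,K$ of rapidly growing weight, and each level other than $0$ has one marked pair.

Each level has a few special targets. To reach one, we choose a set $\xi$ of triples, and the amount left for the other columns is governed by $\rho(\xi)$. If $\rho(\xi)\ne0$, we are forced to take a marked column, and the level below faces one of its own special targets. So in the NO case we pay at all $K$ levels. If $\rho(\xi)=0$, we can move to a range in which the lower levels reach every target at no cost.

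\subsection{The Construction}
Let $L$ be the least integer with $2^L>35(r+8)T^2$. After each level, let $C$ be the total weight of the columns built so far, and let $S$ be the total weight of the unmarked ones. We also maintain a \emph{center} $h$ and a \emph{step} $\theta$, and we write
\[
\mu:=h+T\theta .
\]
The special targets are the numbers $h+i\theta$ for integers $i$ with $|i|<T$.

Level $0$ has $\theta:=K$ and $h:=TK$. Its columns are unmarked and have weights $1,2,4,\ldots,2^{L_0-1}$, where $L_0$ is the least integer with $2^{L_0}>16TK$.

We now describe how to add a level. Unprimed symbols refer to the old columns, and primed symbols to the old and new columns together. Put
\[
U:=C-2h,\qquad V:=C-2\mu,\qquad \theta':=8U,\qquad R:=2T\theta'+2\theta,
\]
\[
h':=(2T^2+T)\theta'+2U+h+(T-1)\theta .
\]
The new level has three kinds of columns:
\begin{enumerate}
\item (Counter Columns.) There are $L$ columns, of weights $U,2U,4U,\ldots,2^{L-1}U$ and total weight $D:=(2^L-1)U$. The first two form the marked pair.
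\item (Triple Columns.) For each $i\in[r]$, there is a column of weight $R\gamma_i$.
\item (Shift Columns.) For each $j\in\{0,\ldots,4\}$, there is a column of weight $\sigma_j:=\mu'-5U+jV$.
\end{enumerate}
In all, $A$ has $n=L_0+K(L+r+5)$ columns.

\subsection{Analysis}
A \emph{selection} is a set of columns, and its weight is the sum of their weights. Its \emph{pattern} is the set of marked columns in it. We write $c(z)$ for the weight of a pattern $z$, and measure the distance between patterns by the size of their symmetric difference. A selection is \emph{balanced} if it has exactly one column from each marked pair. Taking complements maps weight $t$ to $C-t$, preserves distances between patterns, and preserves being balanced.

Lemmas~\ref{lem:sizes}--\ref{lem:sound} hold after every level, and each is proved by induction on the number of levels.

\begin{lemma}[Sizes]\label{lem:sizes}
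We have $K\le\theta$, $T\theta\le h$ and $8\mu\le C$. Moreover, when a level is added, its weights are positive and
\begin{equation}\label{eq:sizes}
2T\theta\le\mu\le U/6,\qquad 5U/6\le V\le U,\qquad C<2U,\qquad \mu'\le C'/2\le D .
\end{equation}
\end{lemma}
\begin{proof}
At level $0$ we have $\mu=2TK$ and $C\ge16TK$. Suppose that the first three bounds hold before a level is added. Then $2T\theta\le\mu$ and $U\ge C-2\mu\ge6\mu$. Hence $V=U-2T\theta\ge5U/6$ and $C=U+2h\le4U/3$. Next,
\[
\mu'=16(T^2+T)U+2U+h+(T-1)\theta\le35T^2U,
\]
so $D\ge(r+8)\mu'$ by the choice of $L$. Each shift weight lies between $3U$ and $\mu'$. Each triple weight is at most $TR=16T^2U+2T\theta\le\mu'$, and also $C\le\mu'$. Therefore
\[
8\mu'\le D\le C'\le D+(r+6)\mu'\le2D .
\]
The bounds $K\le\theta'$ and $T\theta'\le h'$ are immediate.
\end{proof}

The parameters are chosen so that, after using the triple columns given by $\xi$, what is left of the target $h'+i\theta'$ is
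\begin{equation}\label{eq:identity}
h'+i\theta'-R\sum_{k=1}^r\gamma_k\xi_k=R\,\rho(\xi)+(T+i)\theta'+2U+h-(T+1)\theta .
\end{equation}
This follows by substituting \eqref{eq:residual} and the definitions of $h'$ and $R$. It plays the role of the forced expansion in \cite{BX26}. Note that $\theta'\equiv0$ and $R\equiv2\theta \pmod{4U}$.

The interval $[h-T\theta,\,C-\mu)$ has length $U$. So every integer $t$ has a unique \emph{splitting}
\begin{equation}\label{eq:split}
t=aU+s,\qquad a\in\mathbb Z,\qquad h-T\theta\le s<C-\mu .
\end{equation}
If $\mu\le t\le D$, then $0\le a<2^L$, as $0\le h-T\theta\le\mu$. In that case some set of counter columns has weight $aU$, and the marked columns in it are given by the two binary digits of $a\bmod 4$.

\begin{lemma}[Free range]\label{lem:free}
For every pattern $z$ and every integer $t\in[\mu,C-\mu]$, some selection has weight $t$ and pattern $z$. In particular, $\mu\le c(z)+S$.
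\end{lemma}
\begin{proof}
At level $0$, every integer in $[0,C]$ is the weight of a selection. For the induction step, let $t\in[\mu',C'-\mu']$. By taking complements, we may assume that $t\le C'/2\le D$. Let $b\in\{0,1,2,3\}$ encode the part of $z$ in the new marked pair.

Let $g\in[0,4U)$ be the remainder of $t-\sigma_0-bU-\mu$ modulo $4U$. As $4U<5V$, the number $j:=\lfloor g/V\rfloor$ lies in $\{0,\ldots,4\}$. Put $s:=\mu+g-jV$, which lies in $[\mu,C-\mu)$. Then $t-\sigma_j=aU+s$ with $a\equiv b\pmod 4$, and this is the splitting of $t-\sigma_j$. Moreover,
\[
D\ge t-\sigma_j\ge5U-4V\ge U\ge\mu .
\]
So we can take the $j$th shift column and counter columns of weight $aU$. By induction, we can add old columns of weight $s$ with the required pattern.
\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
Suppose that $\mathcal I$ has a perfect matching. Let $z$ be a pattern and $t$ an integer.
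\begin{enumerate}[(a)]
\item If $h-T\theta\le t\le\mu$, then some selection of weight $t$ has a pattern within distance $2$ of $z$.
\item If $c(z)\le t\le c(z)+S$, then some selection of weight $t$ has a pattern within distance $4$ of $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both parts are clear at level $0$. For the induction step, consider first any integer in $[\mu,D]$, with splitting $aU+s$. Call it \emph{good} if $s\ge\mu$. A good integer can be reached using only counter columns and old columns, with a pattern that agrees with $z$ on all the old columns, by Lemma~\ref{lem:free}. This gives distance at most $2$. If the integer is not good, we apply part (a) to $s$ instead, and get distance at most $4$.

(a) Let $h'-T\theta'\le t\le\mu'$. Using \eqref{eq:identity} with $i=-T$ and residual $0$, and then \eqref{eq:sizes},
\[
t-TR\ge2U+h-(T+1)\theta\ge\mu .
\]
So $t$ and $t-TR$ both lie in $[\mu,D]$. If $t$ is good, we are done. Otherwise its splitting has $h-T\theta\le s<\mu$. As $TR\equiv2T\theta\pmod U$, we have $t-TR\equiv s-2T\theta+U\pmod U$. Since $U\ge4T\theta$,
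\[
\mu\le s-2T\theta+U<h-T\theta+U=C-\mu .
\]
Hence $t-TR$ is good. We reach it within distance $2$, and then add the triple columns of a perfect matching. These are unmarked and have total weight $TR$.

(b) The condition on $t$ and $z$ is preserved by taking complements, so we may assume that $t\le C'/2\le D$. If $t\ge\mu$, we are done by the first paragraph. If $t<\mu$, then $c(z)\le t<U$, so $z$ has no new column. Also $t<\mu\le c(z)+S$ by Lemma~\ref{lem:free}. So part (b) for the old columns applies.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
Suppose that $\mathcal I$ has no perfect matching. Then every selection whose weight is within $K$ of a special target is balanced.
\end{lemma}
\begin{proof}
At level $0$ there are no marked pairs. For the induction step, consider a selection of weight $h'+i\theta'+e$, with $|i|<T$ and $|e|\le K$. Recall that $K\le\theta\le U$.

The weight is at most $\mu'-8U+K<\sigma_0$, so the selection has no shift column. Let $\xi$ describe its triple columns. Let its counter columns have weight $aU$, and let its old columns have weight $s\in[0,C]$. By \eqref{eq:identity},
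\begin{equation}\label{eq:forced}
aU+s=R\,\rho(\xi)+(T+i)\theta'+2U+h-(T+1)\theta+e .
\end{equation}
If $\rho(\xi)\le-1$, the right side is at most $-2T\theta'+(2T-1)\theta'+4U<0$, which is impossible. Also $\rho(\xi)\ne0$, as there is no perfect matching. So $1\le\rho(\xi)\le T$, and $k:=2\rho(\xi)-T-1$ satisfies $|k|<T$. Reducing \eqref{eq:forced} modulo $4U$ gives
\[
aU+s\equiv2U+v \pmod{4U},\qquad\text{where } v:=h+k\theta+e .
\]
Here $0\le h-T\theta\le v\le\mu<U$, and $0\le s\le C<2U$. This leaves two cases.
\begin{itemize}
\item $s=v$ and $a\equiv2\pmod4$. The old part of the selection has weight within $K$ of $h+k\theta$, so it is balanced by induction.
\item $s=v+U$ and $a\equiv1\pmod4$. The complement of the old part, among the old columns, has weight $C-U-v=h-k\theta-e$. It is balanced by induction, and hence so is the old part.
\end{itemize}
In both cases the selection has exactly one column of the new marked pair.
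\end{proof}

\subsection*{From selections to the gap}
From now on, $S$ and $h$ denote the values after level $K$.

\begin{lemma}[The gap]\label{lem:gap}
If $\mathcal I$ has a perfect matching, then $\lindisc(A)\le6$. Otherwise $\lindisc(A)\ge K$.
\end{lemma}
\begin{proof}
Suppose that there is a perfect matching, and let $w\in[0,1]^n$. Without changing $Aw$, we may assume that $w$ has at most two fractional coordinates. Let $t$ be an integer nearest to $(Aw)_1$. Let $z^0$ and $z^2$ be the patterns obtained by rounding the marked coordinates of $w$ down and up, respectively. Choose a pattern $z^1$ between them that is within distance $1$ of both. Then $c(z^0)\le t\le c(z^2)+S$.

Every marked weight is at most $S$, as each level has an unmarked counter column of weight $4U$. So the three intervals $[c(z^i),c(z^i)+S]$ cover $[c(z^0),c(z^2)+S]$, and one of them contains $t$. Lemma~\ref{lem:complete}(b) now gives a selection $x$ of weight $t$ whose pattern is within distance $4$ of that $z^i$. The error $A(w-x)$ is at most $1/2$ in the first row, and at most $2+4$ in the second.

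Now suppose that there is no perfect matching. Lemma~\ref{lem:free} with $z=\emptyset$ gives $h\le S$. Let $w$ be $h/S$ on the unmarked columns and $0$ on the marked ones, so that $Aw=(h,0)$. By Lemma~\ref{lem:sound}, every selection either has error more than $K$ in the first row, or has exactly $K$ marked columns and thus error $K$ in the second row.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $M:=L+r+5$. It is polynomial in the size of $\mathcal I$, and $M>12$ as $L\ge9$. Apply the construction with $K:=M^{\lceil2/\varepsilon\rceil}$. Since $L_0\le L+\lceil\log_2K\rceil\le KM$, we have $n\le2KM$, and so
\[
n^{1-\varepsilon}\le2MK^{1-\varepsilon}\le2K/M<K/6 .
\]
By \eqref{eq:sizes}, each level satisfies $C'\le2D<2^{L+1}C$. So all weights have at most $L_0+K(L+1)$ bits, and the reduction takes polynomial time. The theorem now follows from Lemma~\ref{lem:gap}.
\end{proof}

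\section{The Algorithm and its Guarantee}

We now prove Theorem~\ref{thm:alg}. The plan is to round the columns from the longest to the shortest, and to compensate for each one using shorter columns that are nearly parallel to it. The algorithm adds up the costs of these steps.

For the analysis, we look at edges of the zonotope. Near an edge, only a few columns can be changed, and this makes the shorter columns necessary. The exception is when many longer columns point in almost the same direction, and then we charge the cost of the step to those columns.

\subsection{The Algorithm}
Delete the zero columns, and assume that at least one column remains. Sort the columns so that $\|a_1\|\le\cdots\le\|a_n\|$, and write $\hat a_i:=a_i/\|a_i\|$.

Fix an index $j$. Let $t:=\|a_j\|$, and let $\phi$ be a signed standard basis vector with $\ip{\phi}{a_j}=t$. Negate columns as needed so that $\ell_i:=\ip{\phi}{a_i}\ge0$ for all $i$, and write
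\[
a_i=\ell_i\hat a_j+v_i,\qquad d_i:=\|v_i\| .
\]
This notation depends on $j$, which will always be clear from the context. Note that $\ip{\phi}{v_i}=0$ and $\|a_i\|-d_i\le\ell_i\le\|a_i\|$. Define
\begin{equation}\label{eq:tau}
\tau_j:=\min\Bigl\{\,t-\sum_{i<j}\lambda_i\ell_i+\sum_{i<j}\lambda_id_i\ :\ \lambda\in[0,1]^{j-1},\ \sum_{i<j}\lambda_i\ell_i\le t\,\Bigr\}.
\end{equation}
This is a fractional knapsack problem, so it can be solved in polynomial time. Taking $\lambda=0$ shows that $\tau_j\le t$. The algorithm outputs $\tau(A):=\sum_j\tau_j$.

\subsection{Analysis}
Let $\delta:=\lindisc(A)$. It is positive, as a finite set cannot contain a segment.

\begin{lemma}[Rounding]\label{lem:round}
We have $\delta\le\tau(A)$.
\end{lemma}
\begin{proof}
It suffices to show that, for any $w\in[0,1]^n$ and any $j$, we can make $w_j$ integral, without touching the coordinates after $j$, while moving $Aw$ by at most $\tau_j$. We can then do this for $j=n,\ldots,1$ in turn.

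Let $\lambda$ attain \eqref{eq:tau}, and let $g:=t-\sum_{i<j}\lambda_i\ell_i\ge0$. The two numbers
\[
w_jt-\sum_{i<j}\lambda_i(1-w_i)\ell_i\qquad\text{and}\qquad(1-w_j)t-\sum_{i<j}\lambda_iw_i\ell_i
\]
add up to $g$, so one of them is at most $g$. Suppose that it is the first. The other case is symmetric under $w\mapsto\one-w$. There is then an $\alpha\in[0,1]$ for which $g':=w_jt-\alpha\sum_{i<j}\lambda_i(1-w_i)\ell_i$ lies in $[0,g]$. Set $w_j$ to $0$, and raise each $w_i$ with $i<j$ by $\alpha\lambda_i(1-w_i)$. The vector stays in $[0,1]^n$, and $Aw$ changes by
\[
-g'\hat a_j+\alpha\sum_{i<j}\lambda_i(1-w_i)v_i .
\]
This has norm at most $g+\sum_{i<j}\lambda_id_i=\tau_j$.
\end{proof}

For the other direction, we need the following property of the edges of the zonotope.

\begin{lemma}[Edges]\label{lem:edge}
Fix $j$. Let $t'>0$, and let $y\in\R^m$ have $\|y\|_1\le3$. Suppose that
\begin{enumerate}[(a)]
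\item $\ip{y}{a_k}=0$ for some $k\ge j$, and
\item every $i\ge j$ with $|\ip{y}{a_i}|\le3\delta$ satisfies $\ip{y}{a_i}\ge0$ and $\ell_i\ge t'$.
\end{enumerate}
Then some $F\subseteq[j-1]$ has $\sum_{i\in F}\ell_i\ge t'-2\delta$ and $\sum_{i\in F}|\ip{y}{a_i}|\le6\delta$.
\end{lemma}
\begin{proof}
Let $x^0_i:=1$ if $\ip{y}{a_i}<0$, and $x^0_i:=0$ otherwise. Call a set $G$ of indices \emph{cheap} if $\sum_{i\in G}|\ip{y}{a_i}|\le3\delta$. For $b\in\{0,1\}$, let $F_b$ be a cheap subset of $\{i<j:x^0_i=b\}$ that maximizes $P_b:=\sum_{i\in F_b}\ell_i$. We show that $P_0+P_1\ge t'-2\delta$, so that $F:=F_0\cup F_1$ works.

If not, there is a number $s$ with $P_0+\delta<s<t'-P_1-\delta$. Obtain $w$ from $x^0$ by raising coordinate $k$ from $0$ to $s/\ell_k$, which is at most $1$ by (b). Take $x\in\{0,1\}^n$ with $\|A(x-w)\|\le\delta$, and let $G$ be the set on which $x$ and $x^0$ differ. As $\ip{y}{a_k}=0$,
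\[
\sum_{i\in G}|\ip{y}{a_i}|=\ip{y}{A(x-x^0)}=\ip{y}{A(x-w)}\le3\delta .
\]
So $G$ is cheap. By (b), every $i\in G$ with $i\ge j$ has $x^0_i=0$ and $\ell_i\ge t'$.

Now consider
\[
\ip{\phi}{A(x-x^0)}=\sum_{i\in G:\,x^0_i=0}\ell_i\ -\sum_{i\in G:\,x^0_i=1}\ell_i .
\]
It is at most $P_0$ if $G\subseteq[j-1]$, and at least $t'-P_1$ otherwise. But it is within $\delta$ of $\ip{\phi}{A(w-x^0)}=s$, a contradiction.
\end{proof}

\subsection*{Charging to nearby columns}
Let $N:=1$ if $m=2$, and $N:=n$ otherwise. For each $j$ there is a vector $u$ with
\begin{equation}\label{eq:u}
\|u\|_1\le1\qquad\text{and}\qquad d_i\le N|\ip{u}{v_i}|\quad\text{for all } i .
\end{equation}
In general this is Theorem~\ref{thm:plank}. If $m=2$, then all the $v_i$ vanish in the coordinate of $\phi$, and we take $u$ to be the other basis vector.

Let $\ang(i,j):=\min\{\|\hat a_i-\hat a_j\|,\|\hat a_i+\hat a_j\|\}$. It does not depend on the signs of the columns, and it satisfies the triangle inequality. Fix a number $\Delta\ge6N\delta$. Call $j$ \emph{heavy} if $\tau_j>18\Delta$, in which case also $\|a_j\|>18\Delta$. Call $i$ a \emph{neighbor} of $j$ if $i\ge j$ and $\ang(i,j)\le2\Delta/\|a_j\|$.

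\begin{lemma}[Many neighbors]\label{lem:many}
If $j$ is heavy, then the sum of $\|a_j\|/\|a_i\|$ over the neighbors $i$ of $j$ is at least $\Delta/(12N\delta)$.
\end{lemma}
\begin{proof}
Take $u$ as in \eqref{eq:u}, and let $\eta_0:=\Delta/(2Nt)<1$. For $\eta\in[0,\eta_0]$, put $y_\eta:=u+(\eta-\ip{u}{\hat a_j})\phi$. Then $\|y_\eta\|_1\le3$ and $\ip{y_\eta}{a_i}=\ip{u}{v_i}+\eta\ell_i$. So \eqref{eq:u} gives
\begin{equation}\label{eq:d}
d_i\le N|\ip{y_\eta}{a_i}|+\frac{\Delta\ell_i}{2t}\qquad\text{for all } i .
\end{equation}

Call $i\ge j$ \emph{close} if $|\ip{y_\eta}{a_i}|\le3\delta$ for some $\eta\in[0,\eta_0]$. For such an $i$, \eqref{eq:d} gives $d_i\le\Delta\|a_i\|/t$, because $3N\delta\le\Delta/2$ and both $t$ and $\ell_i$ are at most $\|a_i\|$. Hence
\begin{equation}\label{eq:close}
\ell_i\ge(1-\Delta/t)\|a_i\|\ge\max\{t-\Delta,\ \|a_i\|/2\} .
\end{equation}
Also $\bigl\|a_i-\|a_i\|\hat a_j\bigr\|\le d_i+(\|a_i\|-\ell_i)\le2d_i$. So every close index is a neighbor of $j$.

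Say that a close index $i$ \emph{blocks} $\eta$ if $-3\delta\le\ip{y_\eta}{a_i}<0$. This condition defines an interval of real numbers $\eta$, closed on the left and open on the right. Its length is $3\delta/\ell_i\le6\delta/\|a_i\|$, and $\ip{y_\eta}{a_i}=0$ at its right endpoint. We claim that these intervals cover $[0,\eta_0]$. The sum of $6\delta/\|a_i\|$ over the neighbors is then at least $\eta_0$, which is the lemma.

Suppose not, and let $\eta$ be the least point of $[0,\eta_0]$ that is not blocked. Either $\eta=0$, in which case $\ip{y_\eta}{a_j}=0$, or $\eta$ is the right endpoint of one of the intervals. So condition (a) of Lemma~\ref{lem:edge} holds for $y_\eta$. Condition (b) holds with $t':=t-\Delta$, by \eqref{eq:close} and because $\eta$ is not blocked.

Let $F$ be the set given by Lemma~\ref{lem:edge}. Define $\lambda_i:=\alpha$ for $i\in F$ and $\lambda_i:=0$ otherwise, where $\alpha\in[0,1]$ is as large as possible subject to $\sum_i\lambda_i\ell_i\le t$. Then $t-\sum_i\lambda_i\ell_i\le\Delta+2\delta$, and \eqref{eq:d} gives $\sum_i\lambda_id_i\le6N\delta+\Delta/2$. Thus $\tau_j\le3\Delta$, and $j$ is not heavy.
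\end{proof}

\begin{lemma}[Little overlap]\label{lem:overlap}
For every $i$, the sum of $\|a_j\|/\|a_i\|$ over the heavy $j$ that have $i$ as a neighbor is at most $4$.
\end{lemma}
\begin{proof}
All such $j$ have $\|a_j\|\le\|a_i\|$. So it suffices to show that, for each integer $p\ge0$, at most two of them have $2^{-p-1}<\|a_j\|/\|a_i\|\le2^{-p}$.

Suppose that there are three, $k_1<k_2<j$, and use the notation for $j$. For $k\in\{k_1,k_2\}$ we have $\|a_k\|>t/2$, and so
\[
\ang(k,j)\le\ang(i,k)+\ang(i,j)\le\frac{4\Delta}{t}+\frac{2\Delta}{t}=:\beta<1 .
\]
Since $\ip{\phi}{\hat a_k+\hat a_j}\ge1$, this means that $\|\hat a_k-\hat a_j\|\le\beta$. It follows that $\ell_k\ge(1-\beta)\|a_k\|$ and $d_k\le2\beta\|a_k\|$.

Now let $\lambda_{k_1}=\lambda_{k_2}:=t/(\|a_{k_1}\|+\|a_{k_2}\|)\le1$, and let all other entries of $\lambda$ be $0$. This is feasible in \eqref{eq:tau}, and it gives $\tau_j\le\beta t+2\beta t=18\Delta$. This contradicts the assumption that $j$ is heavy.
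\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The lower bound on $\tau(A)$ is Lemma~\ref{lem:round}. For the upper bound, sum $\|a_j\|/\|a_i\|$ over all pairs in which $j$ is heavy and $i$ is a neighbor of $j$. Lemmas~\ref{lem:many} and \ref{lem:overlap} show that the number of heavy indices is at most $48Nn\delta/\Delta$.

For $k\in[n]$, apply this with $\Delta:=49Nn\delta/k$, which is at least $6N\delta$. Fewer than $k$ indices are heavy, so the $k$th largest of the numbers $\tau_j$ is at most $18\Delta=882Nn\delta/k$. Summing over $k$,
\[
\tau(A)\le882\,Nn(1+\ln n)\,\delta .
\]
As $N=n$ in general and $N=1$ for two rows, both bounds follow.
\end{proof}

\section{Declaration of Generative AI Use}
The results, proofs and text of this paper were produced by an AI model. The proofs have not been machine-checked.

\end{document}
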